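\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}{Question}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\mc}{\mathbb{C}}
\newcommand{\mr}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Embedding Stein manifolds in codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that injective holomorphic immersions of a Stein manifold of dimension $n\geq 2$ into $\mc^{n+1}$ satisfy the h-principle with approximation. The same proof works in every positive codimension. It follows that every Stein surface, every Stein threefold, and every parallelizable Stein manifold of dimension at least two is biholomorphic to a closed hypersurface in a Runge domain. We also determine which vector bundles over Stein manifolds of dimension at least two are biholomorphic to domains in Euclidean space, and how many functions are needed to generate the algebra of holomorphic functions. The main step attaches a convex cap of prescribed size to an embedded strongly pseudoconvex domain without creating double points.
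\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X$ be a Stein manifold of dimension $n$. By an \emph{embedding} we mean an injective holomorphic immersion, which need not be proper. An embedding of a compact set is an embedding of some neighborhood of it. Runge domains are understood to be pseudoconvex.

\begin{defn}
A \emph{formal immersion} of $X$ into $\mc^q$ is a continuous, fiberwise injective, complex linear bundle map $\vartheta:TX\to X\times\mc^q$. Functions $f_1,\dots,f_q$ \emph{generate} $\cO(X)$ if the polynomials in $f_1,\dots,f_q$ are dense in $\cO(X)$.
\end{defn}

Eliashberg and Gromov showed that for $q>n$ every formal immersion is homotopic to the differential of a holomorphic immersion; see \cite[\S 2.1.5]{Gromov86}, and \cite{Kolaric} for the version with approximation. We ask whether the immersion can be made injective. For $q>2n$ this follows from general position. For $n\geq2$ and $q\geq[3n/2]+1$ there are even proper embeddings, by \cite{EG92} and \cite{Schurmann}. The case that interests us most is the opposite extreme, $q=n+1$. There the double points of a generic immersion form a divisor, and the Oka principle used in \cite{EG92,Schurmann} is unavailable, because the plane with two points removed is hyperbolic (cf.\ \cite[\S 2.3]{Survey}).

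Our main result is that double points can always be avoided when $n\geq2$.

\begin{thm}\label{thm:main}
Let $X$ be a Stein manifold of dimension $n\geq2$, let $q\geq n+1$, and let $\vartheta$ be a formal immersion of $X$ into $\mc^q$. Let $K\subset X$ be a compact $\cO(X)$-convex set, possibly empty, and let $F_0$ be an embedding of $K$ into $\mc^q$ with $dF_0=\vartheta$ near $K$.

Then for any $\epsilon>0$ there is an embedding $F:X\to\mc^q$ such that:
\begin{itemize}
\item[(a)] $|F-F_0|<\epsilon$ on $K$,
\item[(b)] $dF$ is homotopic to $\vartheta$ through formal immersions, and
\item[(c)] $F$ maps compact $\cO(X)$-convex sets onto polynomially convex sets, and its components generate $\cO(X)$.
\end{itemize}
\end{thm}

The theorem fails for $q=n$. For example, the affine quadric surface is parallelizable but has a nonzero intersection form, so it is not a domain in $\mc^2$. Our second result says that the equidimensional statement does hold for total spaces of vector bundles.

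\begin{thm}\label{thm:tube}
Let $E$ be a holomorphic vector bundle of rank $k\geq1$ over a Stein manifold $X$ of dimension $n\geq2$. The following are equivalent:
\begin{itemize}
\item[1)] $TX\oplus E$ is topologically trivial as a complex vector bundle,
\item[2)] $E$ is biholomorphic to an open subset of $\mc^{n+k}$,
\item[3)] $E$ is biholomorphic to a Runge domain in $\mc^{n+k}$.
\end{itemize}
\end{thm}

The first Runge copy of $\mc^*\times\mc$ in $\mc^2$ was found in \cite{BRS}. Forstneri\v c and Wold \cite{FW20} then constructed Runge tubes around a given polynomially convex submanifold. Theorem \ref{thm:tube} follows from their argument once Theorem \ref{thm:main} supplies the submanifold.

\begin{cor}\label{cor:hyp}
Let $X$ be a Stein manifold of dimension $n\geq2$.
\begin{itemize}
\item[1)] If $n\leq3$, or if $X$ is parallelizable, then $X$ is biholomorphic to a closed hypersurface in a Runge domain in $\mc^{n+1}$.
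\item[2)] If $X$ is parallelizable, then $X\times\mc$ is biholomorphic to a Runge domain in $\mc^{n+1}$, and each relatively compact open subset of $X$ is biholomorphic to an open subset of a smooth algebraic hypersurface in $\mc^{n+1}$.
\item[3)] For $q>n$, the algebra $\cO(X)$ has $q$ generators if and only if $X$ has a formal immersion into $\mc^q$. In particular $X$ embeds in $\mc^{[3n/2]}$, and $\cO(X)$ has $[3n/2]$ generators.
\end{itemize}
\end{cor}

The number $[3n/2]$ is optimal for each $n\geq 2$, already for immersions \cite{Forster70,HJL}. The Runge domain in 1) cannot always be $\mc^{n+1}$ itself, since closed hypersurfaces in $\mc^{n+1}$ have trivial canonical bundle.

\begin{cor}\label{cor:spsc}
Let $X$ be as in Corollary \ref{cor:hyp} 1), let $D\Subset X$ be a strongly pseudoconvex domain with smooth boundary, and let $\zeta\in\partial D$. Then $\overline D$ has an embedding $F$ into $\mc^{n+1}$ with polynomially convex image such that $|F(\zeta)|=1$ and $|F|<1$ on $\overline D\setminus\{\zeta\}$.
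\end{cor}

In particular, the boundary of any strongly pseudoconvex domain in a Stein surface is CR embeddable in $\mc^3$.

Our starting point is the technique of exposing boundary points. Forstneri\v c and Wold \cite{FW09} used it to embed bordered Riemann surfaces in $\mc^2$. It was carried over to strongly pseudoconvex domains in \cite{DiFW}, and to subvarieties by Deng, Forn{\ae}ss and Wold \cite{DFW}. An exposing map attaches a large ball to an embedded domain and stays injective. But the ball hangs on a neck of uncontrolled thinness, so one does not advance through a given manifold in this way. In Theorem \ref{thm:cap} we attach a convex piece along a neck that is \emph{prescribed in advance}.

The idea is to place the new piece in a closed copy of $\mc^n$ which follows the old domain along the neck and then leaves it at an exponential rate. This copy of $\mc^n$ may meet the old domain again, but the unwanted intersections are separated from the neck. One can therefore avoid them by Anders\'en--Lempert theory \emph{inside the source} $\mc^n$, and no room is needed in the normal direction. This is the only place where we use $n\geq2$. We do not settle the case $n=1$, $q=2$, nor the existence of proper embeddings into $\mc^{n+1}$; see Section \ref{sec:tubes}.

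\section{Making an embedding polynomially convex}\label{sec:convex}

In this section we show that in positive codimension a small perturbation of an embedding has polynomially convex image. For totally real manifolds a statement of this kind was proved in \cite{LowWold}.

We write $\widehat L$ for the polynomial hull of a compact set $L\subset\mc^q$. A map that is holomorphic near a compact set $K$, injective on $K$, and immersive at the points of $K$ is an embedding of $K$. This property persists under perturbations that are small on a fixed neighborhood of $K$. We start with a standard criterion.

\begin{lem}\label{lem:criterion}
Let $U$ be a Stein manifold, let $K\subset U$ be compact and $\cO(U)$-convex, and let $O\Subset U$ be an open neighborhood of $K$. Let $F$ be an embedding of $\overline O$ into $\mc^q$, $q\geq\dim U$, such that
\begin{equation}\label{eq:wall}
\widehat{F(K)}\cap F(\partial O)=\emptyset .
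\end{equation}
Then every $f\in\cO(U)$ is a uniform limit on $K$ of polynomials in $F$, and $F(L)$ is polynomially convex for every compact $\cO(U)$-convex set $L\subset K$.
\end{lem}

\begin{proof}
Take an open polynomial polyhedron $\Pi\supset\widehat{F(K)}$ that misses $F(\partial O)$. Then $Z=F(O)\cap\Pi$ is a closed submanifold of $\Pi$. By Cartan's theorems, $Z$ is the common zero set of functions in $\cO(\Pi)$, and $f\circ F^{-1}$ extends from $Z$ to $\Pi$. Since polynomials are dense in $\cO(\Pi)$, the first claim follows. It also follows that each point of $\widehat{F(L)}$ has the form $F(p)$, where $|f(p)|\leq\max_L|f|$ for all $f\in\cO(U)$. Hence $p\in L$.
\end{proof}

\begin{rem}\label{rem:stable}
If $F$ embeds $K$ and $F(K)$ is polynomially convex, then \eqref{eq:wall} holds for every small $O$. Condition \eqref{eq:wall} is open, because it is witnessed by finitely many strict polynomial inequalities. So the conclusions of the lemma hold for all holomorphic maps close enough to $F$ on a fixed neighborhood of $K$.
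\end{rem}

\begin{thm}\label{thm:convex}
Let $U$ be a Stein manifold of dimension $n$, let $K\subset U$ be compact and $\cO(U)$-convex, and let $F:U\to\mc^q$ be an embedding with $q>n$. Then $F$ is a uniform limit, on a neighborhood of $K$, of embeddings of $K$ that map $K$ onto polynomially convex sets.
\end{thm}

\begin{proof}
Let $\rho$ be a smooth strictly plurisubharmonic exhaustion of $U$ with $K\subset O:=\{\rho<0\}$, and put $L_t=\{\rho\leq t\}$. We shall achieve \eqref{eq:wall}.

Let $g$ consist of the first $n$ components of $F$, and fix an open polydisc $\Delta\supset g(L_2)$. By Bishop's theorem on special analytic polyhedra \cite{Bishop}, there are an open set $Y$ with $L_2\subset Y\Subset U$ and $h_1,\dots,h_n\in\cO(U)$ such that $\max|h_i|<1$ on $L_2$ and $\max|h_i|>1$ on $\partial Y$. After adding $(h_1^N,\dots,h_n^N)$ to $g$ for a large $N$, the map $F$ still embeds $L_1$, and
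\begin{equation}\label{eq:proper}
g(L_1)\subset\Delta,\qquad g(\partial Y)\cap\overline\Delta=\emptyset .
\end{equation}
Thus $g$ maps $Y\cap g^{-1}(\Delta)$ properly to $\Delta$, and so has finite fibers there.

For $a\in\partial O$ choose $t_a\in(0,1)$ which is not a value of $\rho$ on the finite set $Y\cap g^{-1}(g(a))$. Choose $e_a\in\cO(U)$ with $|e_a|<1$ on $L_{t_a}$ and $|e_a|>1$ at the points of this finite set outside $L_{t_a}$. Choose also $f_a\in\cO(U)$ with $|f_a|<1$ on $K$ and $|f_a(a)|>1$, and a vector $\nu_a\in\mc^q\setminus dF(T_aU)$. For a small compact neighborhood $N_a$ of $a$ in $\partial O$ we have $|f_a|>1$ on $N_a$, and
\begin{equation}\label{eq:sheets}
\overline Y\cap g^{-1}(g(N_a))\subset\{\rho<t_a\}\cup\{|e_a|>1\},\qquad \nu_a\notin dF(T_pU)\quad(p\in N_a).
\end{equation}
Cover $\partial O$ by finitely many $N_a$, and treat them in order of \emph{decreasing} $t_a$. At the step belonging to $a$ we shall arrange that
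\begin{equation}\label{eq:local}
\widehat{F(K)}\cap F(N_a)=\emptyset,
\end{equation}
changing $F$ arbitrarily little near $L_{t_a}$ and $g$ arbitrarily little on $\overline Y$. Such a change preserves \eqref{eq:proper}, \eqref{eq:sheets}, and the earlier instances of \eqref{eq:local}. It also leaves $F$ an embedding of $L_{t_a}$, and hence of all the sets $L_{t}$ that occur in later steps.

First add $e_a^N$ to the last component of $F$. This does not affect $g$, since $q>n$. For large $N$ the last component is larger in modulus on the compact set $\overline Y\cap g^{-1}(g(N_a))\cap\{\rho\geq t_a\}$ than anywhere on $N_a$. As $F$ is injective on $L_{t_a}$, each point of $F(N_a)$ now has exactly one preimage in $Y$.

By Remmert's theorem, $Z=F(Y\cap g^{-1}(\Delta))$ is a closed subvariety of $\Pi=\Delta\times\mc^{q-n}$. For $p\in N_a$ it is smooth at $F(p)$, with tangent space $dF(T_pU)$. By Cartan's Theorem A there are $P_1,\dots,P_r\in\cO(\Pi)$ which vanish on $Z$ and whose derivatives $\partial_{\nu_a}P_l$ have no common zero on $F(N_a)$. Fix an integer $j$ so large that
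\[
\min_{N_a}\max_l\big|f_a^j\,(\partial_{\nu_a}P_l)\circ F\big|>\max_K\max_l\big|f_a^j\,(\partial_{\nu_a}P_l)\circ F\big| ,
\]
and put $F_\delta=F+\delta f_a^j\nu_a$. On $\overline O$ we have
\[
P_l\circ F_\delta=\delta f_a^j\,(\partial_{\nu_a}P_l)\circ F+O(\delta^2).
\]
Hence for small $\delta>0$ the function $\max_l|P_l|$ is larger at each point of $F_\delta(N_a)$ than on $F_\delta(K)$. Since $\Pi$ is convex, $F_\delta$ satisfies \eqref{eq:local}.

After the last step \eqref{eq:wall} holds, and Lemma \ref{lem:criterion} applies.
\end{proof}

\section{Attaching a convex cap}\label{sec:cap}

The aim of this section is to prove Theorem \ref{thm:cap}, which is the heart of the paper.

\begin{defn}\label{def:cap}
Let $\sigma'\leq\sigma$ be smooth strictly plurisubharmonic functions on an open set $W\subset X$ such that $\{\sigma'\leq s\}$ is compact for some $s>0$. We say that $A'=\{\sigma'\leq0\}$ arises from $A=\{\sigma\leq0\}$ by \emph{attaching a convex cap} if there are an open set $V\Subset W$ and a holomorphic map $x=(x_1,\dots,x_n):X\to\mc^n$ such that:
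\begin{itemize}
\item[(i)] $x$ embeds $\overline V$, the domain $x(V)$ is convex, and $\sigma,\sigma'$ are convex functions of $x$ on $V$,
\item[(ii)] $\sigma'>0$ on $\partial V\cap\{\re x_1\geq-4\}$, and
\item[(iii)] $\sigma=\sigma'$ outside $V\cap\{\re x_1>1\}$.
\end{itemize}
\end{defn}

We identify $V$ with $x(V)$. Every compact convex set $L\subset V$ is $\cO(X)$-convex. This follows from the Oka--Weil theorem, since the hull of $L$ lies in $x^{-1}(x(L))$, and $L$ is open and closed in that set.

\begin{thm}\label{thm:cap}
Let $q>n\geq2$, and let $A'$ arise from $A$ by attaching a convex cap. Then every embedding $F$ of $A$ into $\mc^q$ can be approximated, in the $C^1$-norm on $A$, by embeddings of $A'$.
\end{thm}

We need three lemmas. The first is the Anders\'en--Lempert theorem in the form due to Forstneri\v c and Rosay.

\begin{lem}[\cite{AL}, {\cite[Theorem 2.1]{FRosay}}]\label{lem:AL}
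Let $N\geq2$, and let $\Phi_t$, $t\in[0,1]$, be a smooth isotopy of injective holomorphic maps from a neighborhood of a compact set $L\subset\mc^N$ into $\mc^N$, with $\Phi_0=\mathrm{Id}$. If every $\Phi_t(L)$ is polynomially convex, then $\Phi_1$ is a uniform limit of automorphisms of $\mc^N$ on some neighborhood of $L$.
\end{lem}

A pair $(A,B)$ of compact sets is a \emph{Cartan pair} if $A$, $B$, $A\cap B$ and $A\cup B$ have bases of Stein neighborhoods, and the closures of $A\setminus B$ and $B\setminus A$ are disjoint. Part (i) of the next lemma is Forstneri\v c's splitting lemma. Part (ii) is the solution of the additive Cousin problem with bounds.

\begin{lem}[{\cite[\S 4]{F03}}]\label{lem:split}
Let $(A,B)$ be a Cartan pair in $X$, and let $G$ be a neighborhood of $A\cap B$. For all sufficiently small open neighborhoods $U_A\supset A$ and $U_B\supset B$ the following hold.
\begin{itemize}
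\item[(i)] If holomorphic maps $\gamma_m:G\to X$ converge uniformly to the identity, then for large $m$ there are injective holomorphic maps $\alpha_m:U_A\to X$ and $\beta_m:U_B\to X$, converging uniformly to the identity, with $\gamma_m\circ\beta_m=\alpha_m$ on $U_A\cap U_B$.
\item[(ii)] If holomorphic maps $c_m:G\to\mc^k$ converge uniformly to $0$, then for large $m$ we have $c_m=a_m-b_m$ on $U_A\cap U_B$, where $a_m$ and $b_m$ are holomorphic and converge uniformly to $0$ on $U_A$ and $U_B$ respectively.
\end{itemize}
\end{lem}

The third lemma is a version of an avoidance result of Forstneri\v c and Ritter \cite{FRitter}. They use it in the target, whereas we shall use it in the source.

\begin{lem}\label{lem:avoid}
Let $n\geq2$, let $V\subset\mc^n$ be a bounded open set, and let $\Omega\subset V$ be a compact convex set with nonempty interior. Let $u$ be an embedding of $\Omega$ into $\mc^n$, and let $J$ be a compact set disjoint from $u(\Omega)$ such that $u(\Omega)\cup J$ is polynomially convex. Then $u$ is a uniform limit, on a neighborhood of $\Omega$, of injective holomorphic maps $\theta:V\to\mc^n\setminus J$.
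\end{lem}

\begin{proof}
We may assume that $0$ is an interior point of $\Omega$. Choose $t_0\in(0,1)$ with $t_0V\subset\Omega$. For $t\in[t_0,1]$ let $\Phi_t$ be the identity near $J$ and the map $u(x)\mapsto u(tx)$ near $u(\Omega)$. By the Oka--Weil theorem on $u(\Omega)\cup J$, each set $u(t\Omega)\cup J$ is polynomially convex. By Lemma \ref{lem:AL} there are automorphisms $\Psi$ that approximate $\Phi_{t_0}$ near $u(\Omega)\cup J$. Put $\theta(x)=\Psi^{-1}(u(t_0x))$ for $x\in V$. Then $\theta$ is injective and approximates $u$ near $\Omega$. It omits $J$ because $\Psi(J)\cap u(\Omega)=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cap}]
Put $k=q-n$ and
\[
B=A'\cap V\cap\{\re x_1\geq0\},\qquad C=A\cap B .
\]
These are compact convex subsets of $V$, and $(A,B)$ is a Cartan pair with union $A'$. If $C=\emptyset$ we map $B$ far away by an affine embedding, so we assume $C\neq\emptyset$.

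\smallskip
\emph{Step 1: making $F$ a graph near the neck.}
Choose $s>0$ so small that $\{\sigma\leq3s\}$ is compact and embedded by $F$, and such that $\sigma>3s$ on $\partial V\cap\{\re x_1\geq-4\}$. For $i=1,2$ put
\[
A_i=\{\sigma\leq is\},\qquad\Gamma_i=A_i\cap V\cap\{\re x_1\geq-4\}.
\]
The sets $\Gamma_i$ are compact and convex. By Theorem \ref{thm:convex}, applied on $\{\sigma<3s\}$, we may assume that $F(A_2)$ is polynomially convex. By Lemma \ref{lem:criterion}, so are $F(A_1)$ and the images of all compact convex subsets of $\Gamma_2$.

The normal bundle of $F$ is trivial near the convex set $\Gamma_2$. Hence $F$ extends to a biholomorphic map $\widetilde F$ on a convex neighborhood of $\Gamma_2\times\{0\}$ in $\mc^n\times\mc^k$. Fix $z_0\in\Gamma_2\times\{0\}$. The maps
\[
z\mapsto t^{-1}\big(\widetilde F(z_0+t(z-z_0))-\widetilde F(z_0)\big),\qquad 0<t\leq1,
\]
form an isotopy that starts, at $t=0$, with an affine map. Each of them sends $\Gamma_2\times\{0\}$ to a polynomially convex set. By Lemma \ref{lem:AL}, $\widetilde F$ is approximated near $\Gamma_2\times\{0\}$ by automorphisms $\Psi$ of $\mc^q$.

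We fix one such $\Psi$ and replace $F$ by $\Psi^{-1}\circ F$, which does not affect the assertion. Write $F=(u,v)$ with values in $\mc^n\times\mc^k$. If $\Psi$ was close enough to $\widetilde F$, then $u$ is so close to $x$ near $\Gamma_2$ that $u$ embeds $\Gamma_2$ and, by Remark \ref{rem:stable}, maps its compact convex subsets onto polynomially convex sets. Below, $u^{-1}$ denotes the inverse of $u$ near $\Gamma_2$.

\smallskip
\emph{Step 2: choosing the margins.}
For $x\in\Gamma_2$ and $y\in\mc^k$ put $T(x,y)=(u(x),v(x)+y)$. Since $F$ is injective on $A_2$ and $u$ is injective near $\Gamma_2$, there is $\delta_2>0$ such that
\[
T(x,y)\notin F(A_2)\qquad\text{for } x\in\Gamma_2,\ 0<|y|\leq\delta_2 .
\]
Let $Q=\Gamma_2\times\{|y|\leq\delta_2\}$. The compact set
\[
\Sigma_2=T\big(\{(x,y)\in Q:\ \sigma(x)=2s\ \text{ or }\ |y|=\delta_2\}\big)
\]
is disjoint from $F(A_1)$. Choose a compact polynomially convex neighborhood $S$ of $F(A_1)$ that misses $\Sigma_2$. Then choose $\delta_1\in(0,\delta_2)$ such that $T(\Gamma_1\times\{|y|\leq\delta_1\})$ lies in the interior of $S$. The compact set
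\[
\Sigma_1=T\big(\{(x,y)\in Q:\ \sigma(x)\geq s\ \text{ or }\ |y|\geq\delta_1\}\big)
\]
is disjoint from $F(A)$. Hence
\[
2d:=\dist\big(F(A),\ \Sigma_1\cup(\mc^q\setminus S)\big)>0 .
\]
All these objects stay fixed from now on.

\smallskip
\emph{Step 3: a copy of $\mc^n$ that peels off from $F(A)$.}
For a large integer $m$ put
\[
\phi_m(x)=(e^{-m(x_1+3)},0,\dots,0)\in\mc^k,\qquad \Omega_i^m=\{x\in\Gamma_i:|\phi_m(x)|\leq\delta_i\}\quad(i=1,2).
\]
The set $\Omega_i^m$ is convex, since it is the part of $\Gamma_i$ where $\re x_1\geq-3-m^{-1}\log\delta_i$. For large $m$ this bound lies between $-4$ and $-2$. In particular, $\Omega_1^m$ contains the fixed neighborhood
\[
G=\Gamma_1\cap\{\re x_1\geq-2\}
\]
of $C$, and $\phi_m\to0$ uniformly on $G$.

By the Oka--Weil theorem on $u(\Gamma_2)$, there is a polynomial map $\psi_m:\mc^n\to\mc^k$ with $|\psi_m\circ u-v-\phi_m|<1/m$ on $\Gamma_2$. Its graph $h_m(\xi)=(\xi,\psi_m(\xi))$ satisfies
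\begin{equation}\label{eq:graph}
|h_m(u(x))-T(x,\phi_m(x))|<1/m,\qquad x\in\Gamma_2 .
\end{equation}
The point $T(x,\phi_m(x))$ lies in a fixed compact subset of the interior of $S$ if $x\in\Omega^m_1$. It lies in $\Sigma_2$ if $x\in\partial\Omega^m_2$, and in $\Sigma_1$ if $x\in\Omega_2^m\setminus\Omega_1^m$.

It follows that for large $m$ the compact polynomially convex set $h_m^{-1}(S)$ contains $u(\Omega_1^m)$ and misses the boundary of $u(\Omega_2^m)$. So it is the disjoint union of two compact sets,
\[
h_m^{-1}(S)\cap u(\Omega_2^m)\qquad\text{and}\qquad J_m:=h_m^{-1}(S)\setminus u(\Omega_2^m).
\]
The set $u(\Omega_1^m)$ is a polynomially convex subset of the first one. By the Oka--Weil theorem, $u(\Omega_1^m)\cup J_m$ is polynomially convex. Moreover, for large $m$ and all $\xi\in\mc^n$,
\begin{equation}\label{eq:dichotomy}
\dist(h_m(\xi),F(A))<d\quad\Longrightarrow\quad\xi\in u(\Omega_1^m)\cup J_m .
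\end{equation}
Indeed, such a point $h_m(\xi)$ lies in $S$ and has distance more than $d$ from $\Sigma_1$, so $\xi\notin u(\Omega_2^m\setminus\Omega_1^m)$.

Lemma \ref{lem:avoid} now gives an injective holomorphic map
\[
\theta_m:V\to\mc^n\setminus J_m
\]
which is as close to $u$ as we wish on a neighborhood of $\Omega_1^m$. We take it so close that $\gamma_m=u^{-1}\circ\theta_m$ is within $1/m$ of the identity on $G$, and that each $x\in\Omega_1^m$ has a preimage under $\gamma_m$ at distance less than $1/m$ from $x$. Since $\theta_m$ is injective on all of $V$, this gives
\begin{equation}\label{eq:return}
x'\in V,\quad x\in\Omega_1^m,\quad \theta_m(x')=u(x)\quad\Longrightarrow\quad|x'-x|<1/m .
\end{equation}

\smallskip
\emph{Step 4: gluing.}
Apply Lemma \ref{lem:split} (i) to $\gamma_m|_G$. We take $U_A\Subset\{\sigma<s\}$ and $U_B\Subset V$ so small that $U_A\cap U_B$ is relatively compact in the interior of $G$. On $U_A\cap U_B$ we get $\theta_m\circ\beta_m=u\circ\alpha_m$, and therefore
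\[
h_m\circ\theta_m\circ\beta_m=F\circ\alpha_m+(0,c_m),\qquad c_m=(\psi_m\circ u-v)\circ\alpha_m .
\]
Here $c_m\to0$ uniformly, since $\alpha_m(U_A\cap U_B)\subset G$ for large $m$. After shrinking $U_A$ and $U_B$ independently of $m$, Lemma \ref{lem:split} (ii) gives $c_m=a_m-b_m$ with $a_m,b_m\to0$. Thus
\[
F_m=\begin{cases}F\circ\alpha_m+(0,a_m)&\text{on }U_A,\\ h_m\circ\theta_m\circ\beta_m+(0,b_m)&\text{on }U_B\end{cases}
\]
is a well defined holomorphic map near $A'$, and $F_m\to F$ uniformly on $U_A$.

\smallskip
\emph{Step 5: injectivity.}
For large $m$ the map $F_m$ embeds $A$. It embeds all of $U_B$, because its first $n$ components there form the injective map $\theta_m\circ\beta_m$. It remains to exclude that for infinitely many $m$ there are distinct points $p_m\in A$ and $p_m'\in B$ with $F_m(p_m)=F_m(p_m')$.

Suppose there are, and put $\xi_m=\theta_m(\beta_m(p_m'))$. Then $h_m(\xi_m)-F(p_m)\to0$. As $\xi_m\notin J_m$, it follows from \eqref{eq:dichotomy} that $\xi_m=u(r_m)$ with $r_m\in\Omega_1^m$ for large $m$. By \eqref{eq:return}, $r_m-p_m'\to0$. Since $\re x_1\geq0$ on $B$, we get $r_m\in G$ for large $m$, and \eqref{eq:graph} gives $h_m(\xi_m)-F(r_m)\to0$.

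Hence $F(p_m)-F(r_m)\to0$. Since $F$ is injective on the compact set $A_2$, the distance between $p_m$ and $r_m$ tends to zero, and so does the distance between $p_m$ and $p_m'$. For large $m$ both $p_m$ and $p_m'$ then lie in $U_B$, where $F_m$ is injective. This is a contradiction.
\end{proof}

\section{Embedding the whole manifold}\label{sec:global}

In this section we prove Theorem \ref{thm:main}. We follow the usual scheme of Oka theory \cite{F03,Book}, and treat regular and critical values of an exhaustion function separately. Throughout, $q>n\geq2$.

\begin{lem}\label{lem:noncritical}
Let $\rho$ be a smooth strictly plurisubharmonic function on an open subset of $X$. Assume that $\{\rho\leq b'\}$ is compact for some $b'>b$, and that $\rho$ has no critical values in $[a,b]$. Then every embedding of $\{\rho\leq a\}$ into $\mc^q$ can be approximated, in the $C^1$-norm on this set, by embeddings of $\{\rho\leq b\}$.
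\end{lem}

\begin{proof}
Fix $t\in[a,b]$ and a point $p$ with $\rho(p)=t$. Take coordinates at $p$ given by functions in $\cO(X)$. After a quadratic change of these coordinates, $\rho$ has positive definite real Hessian on the closure of a coordinate ball $V$ around $p$. After an affine change, $x_1(p)=2$ and $d\rho_p$ is a positive multiple of $d\re x_1$. By strict convexity, $\rho>t$ on $\partial V\cap\{\re x_1\geq2-\eta\}$ for some $\eta>0$. Multiplying $x_1-2$ by a large constant, we get $\rho>t$ on $\partial V\cap\{\re x_1\geq-4\}$.

Cover $\{\rho=t\}$ by finitely many of the sets $V\cap\{\re x_1>1\}$ obtained in this way. Choose smooth functions $\chi_1,\dots,\chi_r\geq0$ with compact supports in these sets, such that $\sum\chi_i\leq1$, with equality near $\{\rho=t\}$. For $t'<t''$ put
\[
\sigma_i=\rho-t'-(t''-t')(\chi_1+\dots+\chi_i),\qquad 0\leq i\leq r.
\]
If $t'$ and $t''$ are close enough to $t$, then each pair $\sigma_i\leq\sigma_{i-1}$ satisfies Definition \ref{def:cap}, and the sets $\{\sigma_i\leq0\}$ lead from $\{\rho\leq t'\}$ to $\{\rho\leq t''\}$. The lemma follows from Theorem \ref{thm:cap} and the compactness of $[a,b]$.
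\end{proof}

We recall the geometry of a critical point from \cite[\S 6]{F03} and \cite[Chapter 3]{Book}. Let $\rho$ be a strictly plurisubharmonic Morse exhaustion of $X$ with at most one critical point on each level. After a small modification, $\rho$ is a quadratic polynomial near each critical point, in coordinates $x_1,\dots,x_n\in\cO(X)$. Consider a critical point with value $c$. Its index $l$ is at most $n$. After an affine change of the coordinates, the core of the corresponding handle is a round disc $M\subset\mr^l\times\{0\}$, attached to $A=\{\rho\leq c-\eta'\}$ for a small $\eta'>0$. The sets $\{\rho\leq t\}\cup M$, $c-\eta'\leq t<c$, are holomorphically convex.

For every small $\eta>0$ there are $\eta'\in(0,\eta)$, $b>0$, and a smooth strictly plurisubharmonic function $\tau$ on an open subset of $X$ with the following properties. It has no critical values in $(0,b]$, the set $\{\tau\leq b'\}$ is compact for some $b'>b$, and
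\begin{equation}\label{eq:tau}
\{\rho\leq c-\eta\}\subset\{\tau\leq0\}\subset A\cup M,\qquad\{\rho\leq c+\eta\}\subset\{\tau\leq b\}.
\end{equation}

We also use Mergelyan's theorem for these handlebodies \cite[\S 3.8]{Book}. It says that a map which is holomorphic near $\{\rho\leq t\}$ and smooth on $M$ can be approximated, uniformly on $\{\rho\leq t\}$ and in $C^1(M)$, by maps holomorphic near the union.

\begin{lem}\label{lem:handle}
Let $A$ and $M$ be as above, let $F$ be an embedding of $A$ into $\mc^q$, and let $\vartheta$ be a formal immersion of $X$ that equals $dF$ near $A$. Then $F$ can be approximated in the $C^1$-norm on $A$ by embeddings $F'$ of $A\cup M$ such that $dF'$ is homotopic to $\vartheta$ over $A\cup M$, by a homotopy that stays close to $\vartheta$ on $A$.
\end{lem}

\begin{proof}
The case $l=0$ is trivial, so let $l\geq1$. By Theorem \ref{thm:convex}, after small changes of $F$ and $\vartheta$, we may assume that $F(A)$ is polynomially convex. Then $\mc^q\setminus F(A)$ is $(q-1)$-connected \cite{F94}. Choose slightly larger sublevel sets $A\Subset A_1\Subset A_2$ such that $F$ embeds $A_2$ and $\vartheta=dF$ near $A_2$. Since $l<q$, there is a continuous map $f:M\to\mc^q$ which equals $F$ near $M\cap A_2$ and sends $M\setminus A$ into $\mc^q\setminus F(A)$.

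The restriction of $\vartheta$ to $TM$ is a formal totally real immersion. Totally real immersions satisfy the relative $C^0$-dense h-principle \cite[\S 2.4.5]{Gromov86}. So after a $C^0$-small change away from $M\cap A_2$, the map $f$ is a smooth totally real immersion, and $df$ is homotopic to $\vartheta|_{TM}$ relative to a neighborhood of $M\cap A_2$. As $2l<2q$, a generic perturbation away from $M\cap A_2$ makes $f$ injective. Together, $F$ and $f$ define an injective map of $A\cup M$.

The projection from complex $n$-frames in $\mc^q$ to $l$-frames is a fibration. Lifting the homotopy, we may therefore assume that $\vartheta|_{TM}=df$.

By Mergelyan's theorem there is a map $F_1$, holomorphic near $A_2\cup M$, which is close to $F$ on $A_2$ and to $f$ in $C^1(M)$. For $i>l$ the smooth map $\vartheta(\partial/\partial x_i)-\partial F_1/\partial x_i$ on $M$ is small near $M\cap A_1$. Cutting it off there and using Mergelyan's theorem again, we approximate it on $M$ by a map $g_i$ which is holomorphic near $A_1\cup M$ and small on $A_1$. Put
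\[
F'=F_1+\sum_{i>l}x_ig_i .
\]
Since $x_i=0$ on $M$ for $i>l$, we have $F'=F_1$ on $M$, and $dF'$ is close to $\vartheta$ on $A\cup M$. So $F'$ is immersive there and has the required homotopy class.

Finally, $F'$ is injective on $A\cup M$ if the approximations are good enough. Otherwise there would be pairs of identified points converging to a single point of $A\cup M$. This is impossible at a point of $A$ by the convergence on $A_1$, and at a point of $M\setminus A$ by the convergence in $C^1(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $\rho$ as above, with $0$ a regular value and $K\subset\{\rho<0\}$, such that $F_0$ embeds $\{\rho\leq0\}$ and $dF_0=\vartheta$ near this set. Choose regular values $0=c_0<c_1<\cdots$ tending to infinity, and put $K_j=\{\rho\leq c_j\}$. Starting from $F_0$ and $\vartheta_0=\vartheta$, we construct embeddings $F_j$ of $K_j$ and formal immersions $\vartheta_j$ of $X$ such that for $j\geq1$:
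\begin{itemize}
\item[(1)] $F_j(K_j)$ is polynomially convex, and $\vartheta_j=dF_j$ near $K_j$,
\item[(2)] $F_j$ is as close as we wish to $F_{j-1}$ in the $C^1$-norm on $K_{j-1}$,
\item[(3)] $\vartheta_j$ is homotopic to $\vartheta_{j-1}$ by a homotopy that is as small as we wish on $K_{j-1}$.
\end{itemize}

To cross an interval of regular values we use Lemma \ref{lem:noncritical}. The smaller sublevel set is a deformation retract of the larger one. Hence the linear homotopy between the old and the new differential over the smaller set extends to a homotopy, over the larger set, from the current formal immersion to the new differential. It then extends to $X$ by the homotopy extension property.

To cross a critical value $c$ we first extend the embedding to $A=\{\rho\leq c-\eta'\}$, and then to $A\cup M$ by Lemma \ref{lem:handle}. By \eqref{eq:tau}, the result embeds $\{\tau\leq t\}$ for small $t>0$. Lemma \ref{lem:noncritical}, applied to $\tau$, gives an embedding of $\{\tau\leq b\}$, which we restrict to $\{\rho\leq c+\eta\}$. All approximations are valid on $\{\rho\leq c-\eta\}$.

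After finitely many such steps we reach $K_j$, and we apply Theorem \ref{thm:convex} to obtain (1).

If the errors decrease fast enough, the maps $F_j$ converge to a holomorphic map $F:X\to\mc^q$ satisfying (a). The homotopies in (3) then combine to a homotopy of formal immersions from $\vartheta$ to $dF$. We can also make $F$ so close to $F_j$ on the neighborhood $K_j$ of $K_{j-1}$ that $F$ embeds $K_{j-1}$ and, by Remark \ref{rem:stable}, satisfies the conclusions of Lemma \ref{lem:criterion} on $K_{j-1}$. As this holds for all $j$, the map $F$ is an embedding and satisfies (c).
\end{proof}

\section{Runge tubes and hypersurfaces}\label{sec:tubes}

In this section we prove Theorem \ref{thm:tube} and the corollaries, and we state the questions that our method leaves open.

\subsection{Proof of Theorem \ref{thm:tube}}
Clearly 3) implies 2). Restricting the tangent bundle of $E$ to the zero section shows that 2) implies 1).

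Assume 1), put $q=n+k$, and apply Theorem \ref{thm:main} to the inclusion $TX\to TX\oplus E\cong X\times\mc^q$. The normal bundle of the resulting embedding $F$ is topologically isomorphic to $E$, and hence holomorphically isomorphic to $E$ by the Oka--Grauert principle. Since $X$ is Stein, we may regard $E$ as a holomorphic subbundle of $X\times\mc^q$ complementary to $dF(TX)$. We now argue as in \cite{FW20}. For $t>0$ put
\[
G_t(p,e)=F(p)+te,\qquad(p,e)\in E,
\]
and exhaust the Stein manifold $E$ by compact $\cO(E)$-convex sets $E_1\Subset E_2\Subset\cdots$.

We claim that there are $t_1>t_2>\dots>0$ such that, for $0<t\leq t_j$, the map $G_t$ embeds $E_j$ with polynomially convex image. Let $L\subset X$ be a compact $\cO(X)$-convex set containing the projection of $E_j$. The map $G_1$ is biholomorphic on a neighborhood $N$ of $L$ in $E$, and $G_1(N)$ contains a compact polynomially convex neighborhood $S$ of $F(L)$. For small $t$ we have $tE_j\subset N$ and $G_t(E_j)=G_1(tE_j)\subset S$. The set $tE_j$ is $\cO(E)$-convex, and the functions $f\circ (G_1|_N)^{-1}$, $f\in\cO(E)$, are uniform limits of polynomials on $S$. This proves the claim.

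Apply Lemma \ref{lem:AL} to the isotopy $G_t\circ G_{t_{j+1}}^{-1}$, $t\in[t_{j+1},t_j]$, near $G_{t_{j+1}}(E_j)$. It gives automorphisms $\Theta_j$ of $\mc^q$ such that $\Theta_j\circ G_{t_{j+1}}$ is arbitrarily close to $G_{t_j}$ on $E_j$. Choosing them inductively, we make the maps
\[
H_j=\Theta_1\circ\dots\circ\Theta_{j-1}\circ G_{t_j}
\]
converge to a map $H:E\to\mc^q$ that is as close as we wish to $H_j$ on $E_j$. By Remark \ref{rem:stable}, $H$ then embeds each $E_{j-1}$ with polynomially convex image. Thus $H$ is a biholomorphism onto a Runge domain. \qed

\subsection{Proof of Corollary \ref{cor:hyp} and Corollary \ref{cor:spsc}}

\begin{proof}[Proof of Corollary \ref{cor:hyp}]
The manifold $X$ has the homotopy type of a CW complex of dimension at most $n$, and the space of complex $n$-frames in $\mc^q$ is $2(q-n)$-connected. So a formal immersion exists for $q=[3n/2]$, which equals $n+1$ when $n=2$ or $n=3$. If $X$ is parallelizable, a formal immersion into $\mc^{n+1}$ exists trivially. In both cases its cokernel is a line bundle $E$, which has a holomorphic structure by the Oka principle. Theorem \ref{thm:tube} identifies $E$ with a Runge domain, and the zero section is the hypersurface required in 1).

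If $X$ is parallelizable we may take $E=X\times\mc$. Let $H$ be the biholomorphism onto a Runge domain, let $w$ be the fiber coordinate, and let $O\Subset X$ be open. Approximate $w\circ H^{-1}$ on $H(\overline O\times\{|w|\leq1\})$ by a polynomial $P$ for which $0$ is a regular value. By Rouch\'e's theorem, the zero set of $P\circ H$ in $O\times\{|w|<1\}$ is a holomorphic graph over $O$. This proves 2).

The differentials of any generators of $\cO(X)$ span $T^*X$, and so give a formal immersion. The converse in 3) is Theorem \ref{thm:main} (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spsc}]
Replace $X$ by a Stein neighborhood of $\overline D$ in which $\overline D$ is holomorphically convex. Theorem \ref{thm:main} gives an embedding $F$ into $\mc^{n+1}$ with $F(\overline D)$ polynomially convex. After scaling, $F(\overline D)$ lies in the open unit ball.

Choose local coordinates $(x,y)$ centered at $F(\zeta)$ in which the hypersurface is $\{y=0\}$, and let $\rho(x)$ be a strictly plurisubharmonic defining function for $D$. For small $\epsilon>0$ the function $\rho(x)-\epsilon|x|^2+|y|^2$ is strictly plurisubharmonic. It vanishes at $F(\zeta)$ with nonzero differential, and it is negative at all other nearby points of $F(\overline D)$. So $F(\zeta)$ is locally exposable in the sense of \cite{DFW}. The complement of $F(\overline D)$ is connected, so $F(\zeta)$ can be joined in it to the unit sphere by an arc. By \cite[Theorem 1.1]{DFW}, an automorphism of $\mc^{n+1}$ moves $F(\zeta)$ along this arc to the sphere and keeps the rest of $F(\overline D)$ inside the ball.
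\end{proof}

\subsection{Two questions}
Lemma \ref{lem:avoid} is false for $n=1$ by the Schwarz lemma, so our proof does not answer the following.

\begin{que}
Does Theorem \ref{thm:cap} hold for $n=1$ and $q=2$?
\end{que}

A positive answer would embed every compact bordered Riemann surface in $\mc^2$. By \cite{FW09}, its interior would then embed properly. This would settle the Forster--Bell--Narasimhan conjecture for such surfaces (see \cite[\S 6]{FK}). In higher dimensions, Corollary \ref{cor:hyp} shows that double points are no obstruction to the analogous statement, and only properness remains.

\begin{que}
Is every parallelizable Stein manifold of dimension $n\geq2$ biholomorphic to a closed hypersurface in $\mc^{n+1}$?
\end{que}

\end{document}
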